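\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fF}{\mathcal F}
\newcommand{\la}{\lambda}
\newcommand{\sz}[1]{[\![#1]\!]}

\title{Global regularity for the harmonic map heat flow from surfaces driven by arbitrarily small noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an arbitrarily small noise prevents finite-time blow-up of the harmonic map heat flow from a closed surface into the sphere $S^n$, $n\ge3$. Without noise this flow can blow up. For a general closed target we show that, almost surely, a singularity forms only if a stable harmonic two-sphere bubbles off. The noise is Brownian in time or, for homogeneous targets, fractional with Hurst parameter $H>1/2$. In the first part we fix the noise path and work between stopping times that keep it small. There we show that two solutions which differ by a suitable tiny forcing cannot both rest near an unstable map. In the second part we deduce that each doubling of the gradient has a fixed chance of costing a certain amount of energy, and that these amounts are not summable. For spheres and Brownian noise we also obtain bounds in time average and an invariant measure.
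\end{abstract}

\noindent{\bf Key words.} Harmonic map heat flow; regularisation by noise; stopping times; fractional Brownian motion; stable harmonic spheres; invariant measure.

\noindent{\bf AMS subject classifications.} 60H15, 60H50, 53E99, 58E20, 35B44, 60G22.

\section{Introduction}

This article shows that noise of any positive intensity removes the finite-time singularities of the harmonic map heat flow from a closed surface $\Sigma$ into a large class of closed manifolds $N$. The equation is
\begin{equation}\label{spde}
du=\tau(u)\,dt+X(u)\circ dW,\qquad u(0)=u_0:\Sigma\to N.
\end{equation}
Here $\tau$ is the tension field, the columns of $X$ are vector fields spanning the tangent spaces of $N$, and $W$ is a Gaussian noise which is regular in space and acts on all eigenmodes. For $N=S^n$ with $n\ge3$ we prove that every initial map gives, almost surely, a classical solution for all times. The same holds for every target without non-constant stable harmonic two-spheres. Examples are the compact simple Lie groups and the manifolds of positive isotropic curvature.

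Without noise, solutions are globally smooth for targets of non-positive curvature (Eells and Sampson \cite{ES}). For general targets Struwe \cite{St} constructed solutions with finitely many singular points, at which harmonic spheres bubble off. Chang {\it et al.} \cite{CDY} showed that such singularities occur for the target $S^2$, and hence for every $S^n$ with $n\geq 2$. Later work indicates that they are unstable, see van den Berg and Williams \cite{BW} and D\'avila {\it et al.} \cite{DPW}. It is therefore natural to ask whether noise rules them out.

The closest earlier work is by Hocquet. For the target $S^2$ he extended Struwe's theory to the stochastic flow \cite{H1}, and he proved that blow-up has positive probability under an equivariant noise \cite{H2}. The effect of a noise without symmetry was left open. Global weak solutions of the related Landau--Lifshitz--Gilbert equation are due to Brze\'zniak {\it et al.} \cite{BGJ}. For other equations, a sufficiently strong noise can suppress blow-up with high probability \cite{GV,FL,FGL}, while noise can also cause blow-up \cite{dBD}. Recent global results for singular stochastic equations, such as \cite{BCHZ,SS}, concern equations whose deterministic part does not blow up. We know of no earlier result in which an arbitrarily weak noise makes a geometric flow that does blow up almost surely regular.

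Our energy estimate for fractional noise uses an idea of Gao, Garrido-Atienza and Schmalfu{\ss} \cite{GGS}. They estimate a solution between stopping times at which the noise reaches a small threshold, so that the noise is a small pathwise perturbation on each piece, and then they count the pieces. A related partition appears in Cass {\it et al.} \cite{CLL}. Our main argument has similar stopping times, but the threshold and the length of the pieces shrink with the scale of the solution, and we count the pieces by the energy they dissipate. Three further ideas are borrowed. The removal of the noise by its own flow is the Doss--Sussmann transformation, used for Landau--Lifshitz equations in \cite{GLT}. That random perturbations avoid unstable equilibria is the theme of Pemantle \cite{Pe}. That only stable singularity models should be generic is the principle of Colding and Minicozzi \cite{CM} for mean curvature flow.

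Our results do not settle the case $N=S^2$, where all harmonic spheres are stable. They also say nothing about domains of higher dimension, or about generic initial data for the flow without noise.

The article has two parts. In the first part, Sections 2 and 3, the noise path is fixed. We introduce the stopping times and the notion of a calm interval, on which both the noise and the dissipation are small. On such an interval the gradient cannot double. Moreover, near an unstable map at scale $2^{-j}$, a long enough interval cannot be calm both for the solution and for a slightly forced copy of it.

In the second part, Section 4, we regard the forcing as a Cameron--Martin shift of the noise. It follows that the passage from gradient $2^j$ to gradient $2^{j+1}$ near an unstable map costs energy of order $1/(j\log j)$, with probability at least $1/3$. Since $\sum 1/(j\log j)=\infty$ and the total dissipation is finite, we arrive at the main results, Theorem \ref{main} and Corollary \ref{cor}. A second count of stopping times gives the invariant measure in Theorem \ref{inv}. The proof of the lemma on forced solutions is in the Appendix.

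\section{Preliminaries}

In this section we recall the index form of a map and describe the noise.

\subsection{Harmonic maps and the index form}

Let $(\Sigma,g)$ be a closed connected Riemannian surface and let $N\subset\R^d$ be a closed submanifold with the induced metric. Let $P(y)$ be the orthogonal projection onto $T_yN$. The energy and the tension field of $u:\Sigma\to N$ are
\[
E(u)=\frac12\int_\Sigma|\nabla u|^2,\qquad \tau(u)=P(u)\Delta u=\Delta u+A(u)(\nabla u,\nabla u).
\]
Here $A(y)$ is the second fundamental form, with the sign fixed by this formula. It takes values in the normal space, and we extend it to $\R^d\times\R^d$ by composing with $P(y)$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the inner product of $L^2$.

For $u\in C^1(\Sigma;N)$ let $H^1_u$ be the space of $\varphi\in H^1(\Sigma;\R^d)$ with $\varphi(x)\in T_{u(x)}N$ almost everywhere. On this space we consider the index form and its lower bound,
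\[
Q_u(\varphi,\psi)=\int_\Sigma\nabla\varphi\cdot\nabla\psi-A(u)(\nabla u,\nabla u)\cdot A(u)(\varphi,\psi),\qquad
\Lambda(u)=-\inf_{\|\varphi\|=1}Q_u(\varphi,\varphi).
\]
If $u$ is harmonic, $Q_u$ is the second variation of $E$, and $u$ is called {\em stable} if $Q_u\ge0$.

For $\la\in(0,1]$ let $\Sigma_\la=(\Sigma,\la^{-2}g)$. Working in {\em $\la$-units} at a time $T$ means that we use this metric and the time variable $(t-T)/\la^2$. The quantities $E(u)$ and $\int\|\tau(u)\|^2dt$ are unchanged by this rescaling, and $\Lambda(u)$ is multiplied by $\la^2$. The surfaces $\Sigma_\la$ have area $C\la^{-2}$ and uniformly bounded geometry. In particular, for times $t\le1$ the usual heat kernel and interior parabolic estimates hold on them with constants independent of $\la$.

The following lemma is a local form of the instability argument of Leung \cite{Le}.

\begin{lemma}\label{sphere}
Let $N=S^n$ with $n\ge3$, and let $C_1>0$. There is $\kappa_0\in(0,1)$ such that for small $\la$ every map $u:\Sigma_\la\to S^n$ with $\|\nabla u\|_{C^{1/2}}\le C_1$ and $\|\nabla u\|_\infty\ge1/8$ satisfies $\Lambda(u)\ge\kappa_0$.
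\end{lemma}

\begin{proof}
Let $\chi$ be a Lipschitz function and put $\varphi_a=\chi\,(\mathbf e_a-u^au)$, where $\mathbf e_1,\dots,\mathbf e_{n+1}$ is the standard basis. Then
\[
\sum_a\|\varphi_a\|^2=n\|\chi\|^2,\qquad \sum_aQ_u(\varphi_a,\varphi_a)=n\int|\nabla\chi|^2-(n-2)\int\chi^2|\nabla u|^2 .
\]
By the hypotheses, $\int_{B(x,1)}|\nabla u|^2\ge c>0$ for some $x$. Take for $\chi$ the logarithmic cutoff which equals $1$ on $B(x,1)$ and vanishes outside $B(x,R)$. For small $\la$ we have $\int|\nabla\chi|^2\le C/\log R$ and $\|\chi\|^2\le CR^2$. It remains to fix $R$ large.
\end{proof}

\subsection{The noise and its flow}

Let $(e_k)_{k\ge1}$ be an orthonormal basis of eigenfunctions of $-\Delta$ on $\Sigma$, ordered by their eigenvalues. Let $(\beta_k)$ be independent $\R^r$-valued fractional Brownian motions with Hurst parameter $H\in[1/2,1)$. We set $W_t=\sum_kq_ke_k\beta_k(t)$ and assume that
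\begin{equation}\label{q}
0<q_k\le Ck^{-10},\qquad \log(1/q_k)\le C\log(k+2)\log\log(k+16).
\end{equation}
This condition is preserved when all $q_k$ are multiplied by any $\varepsilon>0$. It covers $q_k=\varepsilon k^{-s}$ with $s\ge10$. It also covers $q_k=\varepsilon k^{-10-\log\log(k+16)}$, for which $W$ is $C^\infty$ in space.

We realise the $\beta_k$ through independent two-sided Wiener processes $B_k$,
\begin{equation}\label{mvn}
\beta_k(t)=c_H\int_{-\infty}^t\big((t-s)^{H-1/2}-(-s)_+^{H-1/2}\big)\,dB_k(s),
\end{equation}
with $\beta_k=B_k$ if $H=1/2$. Let $(\fF_t)$ be the usual filtration of $(B_k)$.

Let $X(y):\R^r\to T_yN$ be linear, surjective and smooth in $y$. We always assume one of the following.
\begin{itemize}
\item[(B)] $H=1/2$, and the integral in \eqref{spde} is a Stratonovich integral.
\item[(F)] $H>1/2$, the integral is a Young integral, and the columns of $X$ are Killing fields.
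\end{itemize}
For any $N$ one may take $X=P$ in case (B). For $N=S^n$ the {\em rotational noise} $X(y)\xi=\xi y$, $\xi\in\mathfrak{so}(n+1)$, is allowed in both cases.

For $x\in\Sigma$ let $\Phi_{s,t}(x,\cdot):N\to N$ be the flow of $dy=X(y)\circ dW_t(x)$. For $t<s$ it is defined as the inverse of $\Phi_{t,s}(x,\cdot)$. Let $\sz{\Phi_{s,t}}$ denote the $C^4(\Sigma\times N)$ norm of $(x,y)\mapsto\Phi_{s,t}(x,y)-y$. By \eqref{q} we have $\sum_kq_k\|e_k\|_{C^8}<\infty$, so the standard theory of flows applies.

\begin{lemma}[see {\cite[Chapter 4]{Ku}} and {\cite[Chapter 11]{FV}}]\label{flow}
Almost surely, $\Phi$ is a flow of diffeomorphisms, and for every $t_0$
\begin{equation}\label{holder}
\sup_{s\ne t\in[0,t_0]}|t-s|^{-1/3}\sz{\Phi_{s,t}}<\infty .
\end{equation}
In case {\rm(B)} this supremum has moments of all orders. In case {\rm(F)} each $\Phi_{s,t}(x,\cdot)$ is an isometry.
\end{lemma}

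\section{The harmonic map flow driven by a H\"older continuous flow of diffeomorphisms}

In this section we fix a flow $\Phi$ satisfying \eqref{holder}. Constants $C$ depend only on $\Sigma$, $N$ and $X$. We also allow a smooth forcing $b=b(t,x)\in\R^r$ with $|b|\le1$, which amounts to replacing $dW$ by $dW+b\,dt$.

Write $u(t,x)=\Phi_{s,t}(x,v(t,x))$. By the chain rule, which is the It\^o--Wentzell formula in case (B), the equation becomes
\begin{equation}\label{v1}
\partial_tv=(D_y\Phi_{s,t})^{-1}\big(\tau(u)+X(u)b\big).
\end{equation}
We take \eqref{v1} as the definition of a solution. By the flow property it does not depend on the choice of $s$. The composition formula for the tension field turns it into
\begin{equation}\label{v2}
\partial_tv=\tau(v)+R(t,x,v,\nabla v)+f,\qquad f=(D_y\Phi_{s,t})^{-1}X(u)b .
\end{equation}
Here $R$ is tangent to $N$ and is a polynomial of degree at most two in $\nabla v$. Its quadratic part is given by the Hessian of $\Phi_{s,t}(x,\cdot)$, and so it vanishes for isometries. There is $\mu\in(0,1)$ such that, whenever $\sz{\Phi_{s,t}}\le\mu$, the coefficients of $R$ are bounded by $C\sz{\Phi_{s,t}}$ in $C^2(\Sigma\times N)$.

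Equation \eqref{v2} is a semilinear parabolic system whose coefficients are H\"older continuous in time. The usual contraction argument in $C^1$ and Schauder estimates give the following facts. For $u_0\in C^1(\Sigma;N)$ there is a unique maximal solution $u\in C([0,T^*);C^1)$, and it depends continuously on $u_0$. For $t>0$ it is $C^3$ in space, and $C^\infty$ if $W$ is. Put
\[
G(t)=\|\nabla u(t)\|_\infty .
\]
If $T^*<\infty$, then $G$ is unbounded on $[0,T^*)$.

Suppose that $\sz{\Phi_{s,t}}\le\la^{1/2}$ for $s\le t\le s+\la^2c_0$, where $c_0\in(0,1)$. In $\la$-units Duhamel's formula gives
\[
\|\nabla v(t)\|_\infty\le(1+Ct)\|\nabla v(0)\|_\infty+C\sqrt t\,\big(1+\sup_{[0,t]}\|\nabla v\|_\infty^2\big).
\]
Hence we can fix $c_0$ such that, for small $\la$ and under this condition on $\Phi$,
\begin{equation}\label{short}
G(s)\le\frac1{2\la}\quad\Longrightarrow\quad G\le\frac1\la\ \text{ on }[s,s+c_0\la^2].
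\end{equation}

\subsection{Stopping times and the energy estimate}

For fractional noise there is no It\^o formula, and we bound the energy by the scheme of \cite{GGS}. Let
\[
S_0=0,\qquad S_{i+1}=\inf\{t>S_i:\ \sz{\Phi_{S_i,t}}+(t-S_i)\ge\mu\}.
\]
By \eqref{holder} the lengths $S_{i+1}-S_i$ are bounded below on bounded time intervals. So only finitely many $S_i$ lie in $[0,t_0]$.

\begin{lemma}\label{enF}
Suppose that $b=0$ and that all $\Phi_{s,t}(x,\cdot)$ are isometries. Then for every $t_0$
\begin{equation}\label{energy}
\sup_{t<t_0\wedge T^*}E(u(t))+\int_0^{t_0\wedge T^*}\|\tau(u)\|^2dt<\infty .
\end{equation}
\end{lemma}

\begin{proof}
On $[S_i,S_{i+1}]\cap[0,T^*)$ we use \eqref{v2} with $s=S_i$. There $|R|\le C(1+|\nabla v|)$ and $|\tau(v)+R|=|\tau(u)|$. Therefore
\[
\frac d{dt}E(v)=-\langle\tau(v),\tau(v)+R\rangle\le-\frac12\|\tau(u)\|^2+C(1+E(v)).
\]
The quantities $1+E(u)$ and $1+E(v)$ are comparable, and the interval has length at most $1$. So on this interval the supremum of $1+E(u)$ and the integral of $\|\tau(u)\|^2$ are bounded by $C(1+E(u(S_i)))$. We iterate this bound over the finitely many $S_i\le t_0$.
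\end{proof}

\subsection{Calm intervals}

Let $\la,\eta\in(0,1)$ and $1\le K\le\la^{-1/2}$, and put
\[
\delta=(\eta+\la^{1/2})^{1/6}.
\]
Let $c_0\la^2\le T\le\sigma\le T+K\la^2$. We call $[T,\sigma]$ {\em calm} for a solution $u$ if
\begin{itemize}
\item[(C1)] $\sz{\Phi_{T,t}}\le\la^{1/2}$ for $t\in[T-c_0\la^2,\sigma]$;
\item[(C2)] $G(T)\le1/\la$, and $G\le2/\la$ on $[T-c_0\la^2,\sigma]$;
\item[(C3)] $K\int_T^\sigma\|\tau(u)\|^2dt\le\eta^2$.
\end{itemize}
On such an interval $v$ always denotes the solution of \eqref{v2} with $s=T$. In particular $v(T)=u(T)$.

\begin{lemma}\label{close}
There are $\delta_0,C_1>0$ such that the following holds if $\delta\le\delta_0$ and $[T,\sigma]$ is calm. In $\la$-units,
\begin{align}
\|\nabla v(t)\|_{C^{1/2}}&\le C_1&&\text{for }-c_0/2\le t\le(\sigma-T)/\la^2,\label{reg}\\
\|v(t)-v(0)\|_{C^1}&\le C_1\delta&&\text{for }0\le t\le(\sigma-T)/\la^2.\label{near}
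\end{align}
In the original units, $G(\sigma)<2/\la$.
\end{lemma}

\begin{proof}
We work in $\la$-units, in which the forcing is $\la^2b$. By (C1) and (C2) we have $|\nabla v|\le3$. Thus \eqref{v2} shows that $|(\partial_t-\Delta)v|\le C$ from time $-c_0$ on. The interior estimate for the heat equation gives \eqref{reg}.

Let $z=v(t)-v(0)$. By \eqref{v1}, (C3) and the Cauchy--Schwarz inequality,
\[
\|z\|\le C\int_0^t\|\tau(u)\|\,ds+CK\la^2\la^{-1}\le C(\eta+\la^{1/2})=C\delta^6 .
\]
Since $z$ is uniformly Lipschitz and $\Sigma_\la$ has dimension two, $\|z\|_\infty\le C\|z\|^{1/2}\le C\delta^3$. Interpolation with \eqref{reg} gives $\|\nabla z\|_\infty\le C\|z\|_\infty^{1/3}\le C\delta$. This is \eqref{near}. Together with (C1) it yields $\la G(\sigma)\le1+C\delta<2$.
\end{proof}

The next lemma is the key result of this part. Fix $\zeta\in C_c^\infty((0,1))$ with $\zeta\ge0$ and $\int\zeta=1$.

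\begin{lemma}\label{sep}
Let $\kappa\in(0,1)$ and $M\ge1$. There are $\delta_1=\delta_1(\kappa,M)$ and $\delta_2$ in $(0,\delta_0]$, the latter independent of $\kappa$ and $M$, with the following property. Let $u$ be a solution with $b=0$ such that
\[
G(T)\le1/\la,\qquad\Lambda(u(T))\ge\kappa\la^{-2}.
\]
Let $16\kappa^{-1}\log(1/\la)\le K\le\la^{-1/2}$, and assume one of the conditions
\[
\text{\rm(i)}\quad E(u(T))\le M\ \text{ and }\ \delta\le\delta_1,\qquad\qquad\text{\rm(ii)}\quad K\delta\le\delta_2 .
\]
Then there is a function $c:\Sigma\to\R^r$, depending only on $u(T)$ and $\la$, which is a combination of the $e_k$ with $k\le\la^{-3}$ and satisfies $\|c\|_\infty\le\la^{-1}$, such that the following holds. Let $u'$ be the solution which equals $u$ up to time $T$ and has the forcing
\begin{equation}\label{force}
b(t,x)=\alpha\la^{-2}\zeta\big((t-T)/\la^2\big)\,c(x),\qquad\alpha=e^{-\kappa K/4}.
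\end{equation}
Then $[T,T+K\la^2]$ is not calm for both $u$ and $u'$.
\end{lemma}

Note that $\alpha\le\la^4$, so that $|b|\le1$ for small $\la$. We prove the lemma in the Appendix.

\section{Global solutions for Brownian and fractional noise}

From now on $\Phi$ is the random flow of Lemma \ref{flow}, $u$ is the maximal solution of \eqref{spde} with $u_0\in C^1(\Sigma;N)$, and constants may also depend on $H$ and $(q_k)$.

\begin{lemma}\label{enB}
The bound \eqref{energy} holds almost surely for all $t_0$. In case {\rm(B)} with the rotational noise on $S^n$ we have in addition
\begin{equation}\label{balance}
\EE\int_0^{t\wedge T^*}\|\tau(u)\|^2ds\le E(u_0)+Ct .
\end{equation}
\end{lemma}

\begin{proof}
Case (F) is Lemma \ref{enF}. In case (B), It\^o's formula on $[0,T^*)$ gives
\[
dE(u)=-\|\tau(u)\|^2dt+\gamma_t\,dt+dm_t ,
\]
where $m$ is a local martingale. The term $\gamma_t$ is half the sum of the second derivatives of $E$ along the flows of the fields $q_ke_kX_l$, where $X_l$ are the columns of $X$. Each such derivative is bounded by $Cq_k^2\|e_k\|_{C^1}^2(1+E(u))$. So $|\gamma_t|\le C(1+E(u))$, and
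\[
e^{-Ct}(1+E(u(t)))+\int_0^te^{-Cs}\|\tau(u)\|^2ds
\]
is a non-negative local supermartingale. It is therefore almost surely bounded.

For the rotational noise the flow of $q_ke_kX_l$ is $u\mapsto e^{sq_ke_k\xi_l}u$, with $\xi_l\in\mathfrak{so}(n+1)$. The second derivative of $E$ along it is $q_k^2\int|\nabla e_k|^2|\xi_lu|^2$. Hence $\gamma_t\le C$, and \eqref{balance} follows by localisation.
\end{proof}

We now introduce stopping times adapted to the scale of the solution. Given $\kappa\in(0,1)$ and a large integer $j$, put
\[
\la=\la_j=2^{-j},\qquad K=K_j=K_0\,j\log j,
\]
where $K_0=K_0(\kappa)$ is chosen in the next lemma. For large $j$ the number $K$ lies in the range required in Lemma \ref{sep}. We call a time $T\in[c_0\la^2,T^*)$ {\em admissible} if
\[
G(t)\le1/\la\quad\text{and}\quad\sz{\Phi_{T,t}}\le\la^{1/2}\qquad\text{for }t\in[T-c_0\la^2,T].
\]
If $T$ is a stopping time, this event belongs to $\fF_T$. Let $\sigma(T)$ be the first time $t\ge T$ at which
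\begin{equation}\label{stop}
t=T+K\la^2,\quad\sz{\Phi_{T,t}}\ge\la^{1/2},\quad K\!\int_T^t\|\tau(u)\|^2ds\ge\eta^2,\quad\text{or}\quad G(t)\ge\frac2\la .
\end{equation}
If $T$ is admissible, then $[T,\sigma(T)]$ is calm. We say that this interval is {\em full} if $\sigma(T)=T+K\la^2$.

For admissible $T$ and $\delta\le\delta_0$, Lemma \ref{close} excludes the last alternative in \eqref{stop}. So if the interval is not full and $\sz{\Phi_{T,t}}<\la^{1/2}$ on $[T,T+K\la^2]$, then
\begin{equation}\label{cost}
\int_T^{\sigma(T)}\|\tau(u)\|^2dt=\frac{\eta^2}K .
\end{equation}

\begin{lemma}\label{third}
There are $K_0$ and $j_0$, depending on $\kappa$, such that the following holds for $j\ge j_0$ and every stopping time $T$. On the event that $T$ is admissible, $\Lambda(u(T))\ge\kappa\la^{-2}$, and {\rm(i)} or {\rm(ii)} of Lemma \ref{sep} holds, we have
\[
\PP\big([T,\sigma(T)]\text{ is full}\mid\fF_T\big)\le\frac23 .
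\]
\end{lemma}

\begin{proof}
We condition on $\fF_T$. The increments of $(B_k)$ after $T$ are then independent Wiener processes, with joint law $\mathbf P$, say, and the forcing $b$ of \eqref{force} is deterministic. Let $\mathcal C$ be the set of these increments for which the interval is full.

Let $I^a$ be the Riemann--Liouville integral of order $a$ with base point $T$, and let $b_k(t)=\int_\Sigma b(t,x)e_k(x)\,dx$. Put
\[
\vartheta_k=\frac{I^{3/2-H}\,\partial_tb_k}{c_H\,\Gamma(H+1/2)\,q_k}\quad\text{on }[T,T+K\la^2],
\]
and $\vartheta_k=0$ elsewhere. We shift $B_k$ by $\int\vartheta_k\,dt$. By \eqref{mvn} and the identity $I^{H+1/2}I^{3/2-H}\partial_tb_k=I^1b_k$, this adds $\int_T^tb\,ds$ to $W_t$ for $t\in[T,T+K\la^2]$. Thus the solution for the shifted noise is, almost surely, the forced solution $u'$ for the original noise.

Suppose that both a sample and its shift lie in $\mathcal C$. Then the whole interval is calm for $u$. Conditions (C2) and (C3) hold for $u'$, and (C1) concerns only the original flow. So the interval is calm for $u'$ as well, which contradicts Lemma \ref{sep}. Writing $\mathbf P'$ for the shifted law, we conclude that $\mathbf P(\mathcal C)+\mathbf P'(\mathcal C)\le1$.

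By the Cameron--Martin theorem and Pinsker's inequality, the total variation distance between $\mathbf P$ and $\mathbf P'$ is at most
\[
\Big(\sum_k\int|\vartheta_k|^2dt\Big)^{1/2}\le C\alpha\la^{-5}\max_{k\le\la^{-3}}q_k^{-1}\le C\exp\Big(-\frac{\kappa K_0}4\,j\log j+Cj\log j\Big),
\]
where we used \eqref{q}. For large $K_0$ and $j$ this is at most $1/3$. Hence $2\mathbf P(\mathcal C)\le4/3$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Assume \eqref{q} and either {\rm(B)} or {\rm(F)}, and let $u_0\in C^1(\Sigma;N)$. Almost surely on the event $\{T^*<\infty\}$ there are $t_i\uparrow T^*$, $x_i\in\Sigma$ and $r_i\downarrow0$ such that the maps $u(t_i,\exp_{x_i}(r_i\,\cdot))$ converge in $C^1_{\rm loc}(\R^2)$ to a non-constant map which extends to a stable harmonic map $S^2\to N$.
\end{theorem}

\begin{proof}
For $2^j>G(0)$ let $T_j$ be the first time at which $G=2^j$, with $T_j=\infty$ if there is no such time. On $\{T^*<\infty\}$ we have $T_j\uparrow T^*$. On this event, \eqref{holder} shows for all large $j$ that $T_j$ is admissible at scale $\la_j$, and that $\sz{\Phi_{T_j,t}}<\la_j^{1/2}$ on $[T_j,T_j+K_j\la_j^2]$.

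Fix $\kappa$ and $M$, and fix $\eta$ with $(2\eta)^{1/6}\le\delta_1(\kappa,M)$. Then $\delta\le\delta_1$ for large $j$. Let $U_j\in\fF_{T_j}$ be the event that $T_j$ is admissible, $E(u(T_j))\le M$ and $\Lambda(u(T_j))\ge\kappa\la_j^{-2}$. Put
\[
Y_j=K_j^{-1}\mathbf 1_{U_j}\mathbf 1_{\{[T_j,\sigma(T_j)]\text{ is not full}\}} .
\]
Since $\sigma(T_j)\le T_{j+1}$, the variable $Y_j$ is $\fF_{T_{j+1}}$-measurable, and the intervals $[T_j,\sigma(T_j)]$ do not overlap. By \eqref{cost} and Lemma \ref{enB},
\[
\sum_jY_j<\infty\qquad\text{almost surely on }\{T^*<\infty\}.
\]

Let $\nu_m$ be the first index at which the partial sums of $(Y_j)$ exceed $m$. Then $\{j\le\nu_m\}\in\fF_{T_j}$ and $Y_j\le1$, so that
\[
\EE\sum_{j\le\nu_m}\EE[Y_j\mid\fF_{T_j}]\le m+1 .
\]
Hence $\sum_j\EE[Y_j\mid\fF_{T_j}]$ is almost surely finite wherever $\sum_jY_j$ is. Lemma \ref{third} gives $\EE[Y_j\mid\fF_{T_j}]\ge\mathbf 1_{U_j}/(3K_j)$ for large $j$. Therefore
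\[
\sum_j\frac{\mathbf 1_{U_j}}{j\log j}<\infty\qquad\text{almost surely on }\{T^*<\infty\}.
\]
As $\sum1/(j\log j)$ diverges, $U_j$ fails for infinitely many $j$. This holds simultaneously for all rational $\kappa$ and all integers $M$, and the energy is bounded on $[0,T^*)$. We obtain
\begin{equation}\label{liminf}
\liminf_{j\to\infty}\la_j^2\Lambda(u(T_j))\le0\qquad\text{almost surely on }\{T^*<\infty\}.
\end{equation}

Fix such a sample and a subsequence which realises the lower limit. Choose $x_j$ with $|\nabla u(T_j,x_j)|=2^j$. Let $v_j$ be the solution of \eqref{v2} with $s=T_j$, written in $\la_j$-units and in normal coordinates at $x_j$. By \eqref{reg}, applied to the calm interval $[T_j,T_j]$, the maps $v_j(t)$ are bounded in $C^{3/2}_{\rm loc}$ for $t\in[-c_0/2,0]$. By \eqref{v1} and Lemma \ref{enB},
\[
\int_{-c_0}^0\|\partial_tv_j\|^2dt\le C\int_{T_j-c_0\la_j^2}^{T^*}\|\tau(u)\|^2dt\longrightarrow0 .
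\]
So a further subsequence converges in $C^1_{\rm loc}$, uniformly in $t\in[-c_0/2,0]$, to a map $w:\R^2\to N$ which does not depend on time. This map has finite energy and $|\nabla w(0)|=1$.

In these units the term $R$ in \eqref{v2} is $O(\la_j^{1/2})$. Hence $w$ is weakly harmonic, and being $C^1$ it is smooth. By the removable singularity theorem of Sacks and Uhlenbeck \cite{SU}, a harmonic map $\R^2\to N$ of finite energy extends to a smooth harmonic map $S^2\to N$.

Let $\varphi$ be a smooth compactly supported tangent field along $w$. Using $P(v_j(0))\varphi$ as a test field in \eqref{liminf}, we find $Q_w(\varphi,\varphi)\ge0$. The index form is conformally invariant, and a point has zero $H^1$-capacity in dimension two. So the extension of $w$ to $S^2$ is stable.
\end{proof}

\begin{corollary}\label{cor}
Assume \eqref{q} and either {\rm(B)} or {\rm(F)}. If every stable harmonic map $S^2\to N$ is constant, then $T^*=\infty$ almost surely, for every $u_0\in C^1(\Sigma;N)$. This is the case if
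\begin{itemize}
\item[\rm(a)] $N=S^n$ with $n\ge3$;
\item[\rm(b)] the universal cover of $N$ is an irreducible compact symmetric space with $\pi_2=0$, for instance if $N$ is a compact simple Lie group with a bi-invariant metric;
\item[\rm(c)] $\dim N\ge4$ and $N$ has positive isotropic curvature.
\end{itemize}
\end{corollary}

\begin{proof}
The first statement is immediate from Theorem \ref{main}. In case (a), the identity in the proof of Lemma \ref{sphere}, taken on $S^2$ with $\chi=1$, shows that every non-constant harmonic sphere is unstable. The same conclusion is due to Burstall {\it et al.} \cite{BRS} in case (b), and to Micallef and Moore \cite{MM} in case (c).
\end{proof}

Some non-degeneracy in space is necessary. If the rotational noise acts only on the constant mode $e_1$, then $R=0$ in \eqref{v2}. The solution is then a rotation of the deterministic one and blows up at the same time.

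We finish with the long-time behaviour.

\begin{theorem}\label{inv}
Let $N=S^n$ with $n\ge3$, and consider the rotational noise in case {\rm(B)}, under \eqref{q}. For every $p\in(0,2)$ there is $C_p$ such that
\begin{equation}\label{avg}
\EE\int_0^t\|\nabla u(s)\|_\infty^p\,ds\le C_p\,(1+E(u_0)+t)
\end{equation}
for all $u_0\in C^1(\Sigma;S^n)$ and $t\geq0$. The solutions form a Feller process on $C^1(\Sigma;S^n)$. It has an invariant probability measure, which is carried by maps of class $C^3$.
\end{theorem}

\begin{proof}
By Corollary \ref{cor} we have $T^*=\infty$. Let $\kappa=\kappa_0$ be given by Lemma \ref{sphere}, with $C_1$ from Lemma \ref{close}. Fix a large $j$ and put $\eta=\frac12(\delta_2/K)^6$. Then condition (ii) of Lemma \ref{sep} holds. Starting from $\sigma_0=0$, define for $i\ge1$
\begin{align*}
a_i&=\inf\{s\ge\sigma_{i-1}:\ 1/(4\la)\le G(s)\le1/(2\la)\},\\
t_i&=\inf\{s\ge a_i+c_0\la^2:\ G(s)\ge1/(8\la)\},\qquad\sigma_i=\sigma(t_i).
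\end{align*}
Let $\mathcal N$ be the number of $i$ with $t_i\le t$. The set of times at which $1/(4\la)\le G\le1/(2\la)$ is covered by the intervals $[a_i,a_i+c_0\la^2]$ and $[t_i,\sigma_i]$. Its part in $[0,t]$ therefore has measure at most $(K+1)\la^2(\mathcal N+1)$.

We now count these stopping times. Call an interval $[m,m+1]$, $m\in\mathbb N_0$, bad if the H\"older constant \eqref{holder} of $\Phi$ on $[(m-1)^+,m+2]$ is at least $\la^{1/2}(K\la^2)^{-1/3}$. For large $j$ this threshold exceeds $\la^{-1/8}$. By Lemma \ref{flow} and the stationarity of the increments of $W$, an interval is bad with probability at most $C\la^2$. Each unit interval contains at most $C\la^{-2}$ of the times $a_i$ and $t_i$. Call $i$ bad if $a_i$ or $t_i$ lies in a bad interval. The expected number of bad $i$ with $t_i\le t$ is then at most $C(1+t)$.

If $i$ is not bad, then $t_i$ is admissible, by \eqref{short} and the definition of $t_i$. If $t_i$ is admissible, then $\Lambda(u(t_i))\ge\kappa_0\la^{-2}$ by Lemmas \ref{close} and \ref{sphere}. Lemma \ref{third} then shows that $[t_i,\sigma_i]$ is not full with conditional probability at least $1/3$. If it is not full and $i$ is not bad, then \eqref{cost} holds. Summing over $i$ and using \eqref{balance}, we get
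\[
\frac{\eta^2}K\Big(\frac13\EE\mathcal N-C(1+t)\Big)\le\EE\int_0^{t+1}\|\tau(u)\|^2ds\le E(u_0)+C(1+t).
\]
Thus $\EE\mathcal N\le CK^{13}(1+E(u_0)+t)$. Since $\sum_jK_j^{14}\la_j^{2-p}<\infty$, summation over $j$ gives \eqref{avg}.

The Markov property follows from uniqueness and the independence of the increments of $W$. The Feller property follows from $T^*=\infty$ and the continuous dependence on $u_0$.

It remains to prove tightness of the time averages of the laws of $u(s)$. Let $\la$ be small. If $G(s)\le1/(2\la)$, then by \eqref{short} and Lemma \ref{flow} the time $s+c_0\la^2$ is admissible, except on an event whose probability tends to zero with $\la$, uniformly in $s$. At an admissible time, \eqref{reg} places $u$ in a compact subset of $C^1$ which depends only on $\la$. Together with \eqref{avg} this gives tightness. The Krylov--Bogoliubov theorem yields an invariant measure, and it is carried by $C^3$ maps because solutions are $C^3$ at positive times.
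\end{proof}

\section{Appendix}

This section contains the proof of Lemma \ref{sep}.

\begin{proof}
We work in $\la$-units and write $w=u(T)$, $Q=Q_w$ and $\Lambda=\Lambda(w)$. Then $|\nabla w|\le1$, and so $\kappa\le\Lambda\le C$. Let $J$ be the self-adjoint operator associated with $Q$ on the square integrable tangent fields along $w$. Its spectrum is discrete. There is $C_0$ such that
\begin{equation}\label{garding}
\|\varphi\|_{H^1}^2\le Q(\varphi,\varphi)+C_0\|\varphi\|^2\le C\|\varphi\|_{H^1}^2,\qquad\varphi\in H^1_w .
\end{equation}
Both (i) and (ii) allow us to assume that $\delta$ is small, and hence so is $\la\le\delta^{12}$.

\medskip\noindent{\it Step 1: the choice of $c$.}
Let $J\varphi_*=-\Lambda\varphi_*$ with $\|\varphi_*\|=1$. By \eqref{garding}, $\|\varphi_*\|_{H^1}\le C$. Put
\[
\tilde c=X(w)^*\big(X(w)X(w)^*\big)^{-1}\varphi_*,
\]
where the inverse is taken on $T_wN$. Then $X(w)\tilde c=\varphi_*$ and $\|\tilde c\|_{H^1}\le C$.

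Let $c$ be the projection of $\tilde c$ onto the eigenfunctions of $-\Delta$ on $\Sigma_\la$ with eigenvalue at most $\la^{-1/2}$. Then $\|c-\tilde c\|\le C\la^{1/4}\le C\delta$. On the diagonal, the kernel of this projection is at most $e$ times the heat kernel at time $\la^{1/2}$, hence at most $C\la^{-1/2}$. It follows that $\|c\|_\infty\le C\la^{-1/4}$ and that at most $C\la^{-5/2}$ eigenfunctions occur. So $c$ has the stated properties.

Suppose now, for a contradiction, that the interval is calm for both $u$ and $u'$. Let $v$ and $v'$ be the corresponding solutions of \eqref{v2}. By Lemma \ref{close}, both stay within $C\delta$ of $w$ in $C^1$ for $t\in[0,K]$. Using (C1), the forcing term in the equation for $v'$ satisfies
\begin{equation}\label{f}
\|f(t)-\alpha\zeta(t)\varphi_*\|\le C\delta\alpha\,\zeta(t).
\end{equation}

\medskip\noindent{\it Step 2: the equation for the difference.}
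Let $z=v'-v$ and $\psi=P(w)z$. We claim that for all $\varphi\in H^1_w$
\begin{equation}\label{lin}
\big|\langle\partial_t\psi,\varphi\rangle+Q(\psi,\varphi)-\langle f,\varphi\rangle\big|\le C\delta\|\psi\|_{H^1}\|\varphi\|_{H^1}.
\end{equation}

Near each $y\in N$ the manifold is a graph $p\mapsto y+p+\Gamma(y,p)$ over $T_yN$, where $\Gamma$ is smooth and vanishes to second order at $p=0$. Let $p=P(w)(v-w)$ and $p'=P(w)(v'-w)$. These are $O(\delta)$ in $C^1$, and $p'-p=\psi$. We have
\[
z=\psi+L\psi,\qquad L=\int_0^1D_p\Gamma\big(w,p+s(p'-p)\big)\,ds,\qquad|L|+|\nabla L|\le C\delta .
\]
Consequently $|z-\psi|+|\nabla(z-\psi)|\le C\delta(|\psi|+|\nabla\psi|)$. Taylor's formula now gives
\begin{multline*}
A(v')(\nabla v',\nabla v')-A(v)(\nabla v,\nabla v)\\
=DA(w)[\psi](\nabla w,\nabla w)+2A(w)(\nabla w,\nabla\psi)+O(\delta)\big(|\psi|+|\nabla\psi|\big).
\end{multline*}
The second term on the right is normal, so it is orthogonal to $\varphi$. For the first term we differentiate the identity $A(y)(\xi,\xi)\cdot P(y)\varphi=0$ in the tangent direction $\psi$. This gives
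\[
DA(w)[\psi](\nabla w,\nabla w)\cdot\varphi=A(w)(\nabla w,\nabla w)\cdot A(w)(\psi,\varphi).
\]
By (C1), the two terms $R$ differ by $O(\la^{1/2})(|z|+|\nabla z|)$. We subtract the equations \eqref{v2} for $v'$ and $v$, test with $\varphi$, and integrate $\Delta z$ by parts. Since $\langle\partial_tz,\varphi\rangle=\langle\partial_t\psi,\varphi\rangle$, we obtain \eqref{lin}.

\medskip\noindent{\it Step 3: comparison with the linear solution.}
Let $\theta'=\Lambda\theta+\zeta$ with $\theta(0)=0$. Then $0\le\theta(t)\le e^{\Lambda t}$ for all $t$, and $\theta(t)\ge e^{\Lambda(t-1)}$ for $t\ge1$. Put $\rho=\psi-\alpha\theta\varphi_*$, so that $\rho(0)=0$. By \eqref{f} and \eqref{lin},
\[
\big|\langle\partial_t\rho,\varphi\rangle+Q(\rho,\varphi)\big|\le C\delta\big(\|\rho\|_{H^1}+\alpha e^{\Lambda t}\big)\|\varphi\|_{H^1}.
\]
We take $\varphi=\rho$ and use \eqref{garding} and $Q(\rho,\rho)\ge-\Lambda\|\rho\|^2$. This yields
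\[
\frac12\frac d{dt}\|\rho\|^2\le-(1-C\delta)Q(\rho,\rho)+C\delta\|\rho\|^2+C\delta\alpha^2e^{2\Lambda t}
\le(\Lambda+C\delta)\|\rho\|^2+C\delta\alpha^2e^{2\Lambda t}.
\]
By Gronwall's lemma,
\begin{equation}\label{rho}
\|\rho(t)\|^2\le C\delta t\,e^{C\delta t}\alpha^2e^{2\Lambda t}.
\end{equation}
In case (ii) we choose $\delta_2$ so small that \eqref{rho} gives $\|\rho(K)\|\le\frac12\alpha\theta(K)$. Then
\begin{equation}\label{big}
\|\psi(K)\|^2\ge C^{-1}\alpha^2e^{\kappa K}.
\end{equation}

\medskip\noindent{\it Step 4: a spectral gap in case {\rm(i)}.}
Here $K\delta$ need not be small, and we use the energy bound instead. We have
\[
Q(\varphi,\varphi)\ge\int|\nabla\varphi|^2-V|\varphi|^2,\qquad V=C|\nabla w|^2,
\]
where $V\le C$ and $\int V\le CM$. Let $h_1,\dots,h_m$ be orthonormal eigenfunctions of the scalar operator $-\Delta-V$ with eigenvalues at most $-\kappa/2$. Then $\int Vh_i^2\ge\kappa/2$ for each $i$. Moreover,
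\[
\sum_ih_i(x)^2\le e^{\Delta+V}(x,x)\le e^{\sup V}e^{\Delta}(x,x)\le C .
\]
Hence $m\le CM/\kappa$. By the min-max principle, $J$ has at most $CM/\kappa$ eigenvalues below $-\kappa/2$. So there is $\nu\in(\kappa/2,\kappa)$ such that $-\nu$ has distance at least $\gamma=\gamma(\kappa,M)\in(0,1)$ from the spectrum of $J$.

Let $Z=-\operatorname{sign}(J+\nu)$ and $\mathcal V(t)=\langle\psi(t),Z\psi(t)\rangle$. Since $Z\varphi_*=\varphi_*$ and $\theta(1)\ge1$, the bound \eqref{rho} at $t=1$ gives $\mathcal V(1)\ge\alpha^2/2$ for small $\delta$.

The operator $Z$ is an isometry of $L^2$ which commutes with $J$. By \eqref{garding} it is therefore bounded on $H^1_w$. The gap gives $|J+\nu|\ge C^{-1}\gamma\,(J+C_0)$. For $t\ge1$ we have $f=0$, and \eqref{lin} with $\varphi=Z\psi$ yields
\[
\frac12\mathcal V'\ge\nu\mathcal V+\big\||J+\nu|^{1/2}\psi\big\|^2-C\delta\|\psi\|_{H^1}^2\ge\nu\mathcal V+(C^{-1}\gamma-C\delta)\|\psi\|_{H^1}^2 .
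\]
We choose $\delta_1$ so small that the last coefficient is non-negative. Then $\mathcal V'\ge2\nu\mathcal V$ on $[1,K]$, with $2\nu\geq\kappa$. Since $\|\psi\|^2\ge\mathcal V$, the bound \eqref{big} holds in case (i) too.

\medskip\noindent{\it Step 5: conclusion.}
By the choice of $\alpha$ and the lower bound on $K$, we have $\alpha^2e^{\kappa K}=e^{\kappa K/2}\ge\la^{-8}$. On the other hand, $\psi$ is bounded and $\Sigma_\la$ has area $C\la^{-2}$, so that $\|\psi(K)\|^2\le C\la^{-2}$. For small $\la$ this contradicts \eqref{big}.
\end{proof}

\end{document}
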